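# Symmetry breaking for all representations of the rank one orthogonal pair

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we classify the conformally covariant differential operators from an arbitrary irreducible homogeneous bundle on $S^n$ to one on $S^{n-1}$. We then classify all symmetry breaking operators between principal series of $SO(n+1,1)\supset SO(n,1)$, and determine the branching multiplicity for every pair of irreducible representations. Spin representations and all singular parameters are included. The main observation is that the restriction of a generalized Verma module is a sum of tilting modules, except in the blocks that come from finite-dimensional branching.

## 1. Introduction

Let $n\ge 3$, and let $G\supset G'$ be the preimages of $SO(n+1,1)\supset SO(n,1)$ in $Spin(n+2,\mathbb C)$, with complexified Lie algebras $\mathfrak g\supset\mathfrak g'$. Each group has two components and a sign character $\mathrm{sgn}$. Representations are Casselman–Wallach representations. We write $\mathbb N=\{0,1,\dots\}$, and $\mathbf 1(\cdot)$ for the indicator of a condition.

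The groups act on $S^n\supset S^{n-1}$. Let $P\supset P'$ be the stabilizers of a point $o\in S^{n-1}$. The group $P$ is generated by $Spin(n)$, $\exp(\mathbb RH)$, $\gamma=\exp(\pi iH)$ and $N\cong\mathbb R^n$, where $H\in\mathfrak g'$ acts by $1$ on $\mathfrak n$.

Let $I=I_\delta(V,\lambda)$ be the unnormalized principal series induced from the irreducible $P$-module on which $Spin(n),H,\gamma$ act by $V,\lambda,\delta$. Define $J=J_\varepsilon(W,\nu)$ for $G'$ likewise. Let $M$ and $\Delta$ be the generalized Verma modules of $\mathfrak g$ and $\mathfrak g'$ induced from the dual $P$- and $P'$-modules. Put
$$k=\nu-\lambda,\qquad \eta=\mathbf 1\big(k\in\mathbb Z,\ \delta=(-1)^k\varepsilon\big),\qquad [V:W]=\dim\operatorname{Hom}_{Spin(n-1)}(V,W).$$
By [KOSS, Thm. 2.4], the differential operators in $\operatorname{Hom}_{G'}(I,J)$ form the space $\operatorname{Hom}_{\mathfrak g'}(\Delta,M)$ if $\eta=1$, and vanish otherwise.

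### Previous results

Kobayashi, Ørsted, Somberg and Souček [KOSS] posed the problems of finding $\operatorname{Hom}_{\mathfrak g'}(\Delta,M)$ and the structure of $M|_{\mathfrak g'}$. They solved them for trivial $V$, recovering Juhl's operators [Ju], and partly for spinors. The later results are as follows.

- For differential forms, the differential operators were classified in [KKP] and [FJS].
- Kobayashi and Speh found $\dim\operatorname{Hom}_{G'}(I,J)$ for scalars [KS1] and for forms [KS2]. For general $V,W$ they constructed a holomorphic family of operators and proposed a classification scheme [KS2].
- For $n=3$, with $V$ of integer spin $N$ and $W$ of weight $m$, Pérez-Valdés classified the differential operators when $|m|\ge N$. He lists the case $|m|<N$, $N\geq2$, as open [PV].
- For irreducible representations, [KS1] treats the constituents of spherical principal series, and [KS2] treats trivial infinitesimal character. A law for the infinitesimal characters of self-dual finite-dimensional representations was announced in [KS3]. Kobayashi [K] proved that multiplicities are constant on certain regions of nonsingular parameters. The local Gross–Prasad conjecture concerns only generic $L$-packets.

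### New results

Call a pair of infinitesimal characters of $\mathfrak g,\mathfrak g'$ **resonant** if they belong to irreducible finite-dimensional modules $F$ and $F'\subset F|_{\mathfrak g'}$. This condition is invariant under taking duals.

If $(M,\Delta)$ is resonant, each of the two modules occurs in a Bernstein–Gelfand–Gelfand (BGG) resolution, in a well-defined **degree**. For $s=0,1$ put
$$e_s=\mathbf 1\big((M,\Delta)\text{ is resonant and }\deg\Delta=\deg M+s\big).$$

**Theorem 1.** *For all $V,W,\lambda,\nu$,*
$$\dim\operatorname{Hom}_{\mathfrak g'}(\Delta,M)=[V:W]\,\mathbf 1(k\in\mathbb N)+e_1 .$$
*These spaces are spanned by the explicit homomorphisms $\hat\varphi$ of §3 and their composites with BGG maps of $\mathfrak g'$.*

*Let $X\neq0$ be a component of $M|_{\mathfrak g'}$ for one generalized infinitesimal character. In the non-resonant case $X$ is a tilting module, so it is determined by its character. In the resonant case there is an exact sequence $0\to\Delta'\to X\to Y\to0$, where $\Delta'$ is a generalized Verma module of degree $\deg M$ and $Y$ is tilting or zero. This sequence splits if $n$ is even.*

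Thus every differential operator is built from Juhl-type operators and twisted versions of "restrict a form, then apply $d$". Theorem 1 concerns complex Lie algebras, so it applies in every signature. For $n=3$ and $|m|<N$, it gives dimension $2$ if $\lambda,\nu\in\mathbb Z$ and $|m|<\frac32-\lambda<\nu-1\le N$, and dimension $\mathbf 1(k\in\mathbb N)$ otherwise.

**Theorem 2.** *For all principal series $I$ and $J$,*
$$\dim\operatorname{Hom}_{G'}(I,J)=[V:W]+\eta\,(e_0+e_1).$$

We recall the classification of irreducible representations ([Co]; see also [KS2, Ch. 15]). For each irreducible finite-dimensional representation $F$ of $G$, the BGG complex gives an exact sequence
$$0\to F\to I_0(F)\to\dots\to I_n(F)\to F\otimes\mathrm{sgn}^n\to0 .$$
Here $I_j(F)$ is a principal series, except that $I_{n/2}(F)$ is a sum of two isomorphic irreducible principal series. Write $V_j(F)$ for its fibre. The successive images $\Pi_0(F)=F,\ \Pi_1(F),\dots,\Pi_{n+1}(F)$ are irreducible, and
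$$\Pi_{n+1-j}(F)\cong\Pi_j(F)\otimes\mathrm{sgn}^n.\tag{1}$$
Every other irreducible representation is a principal series. (Limits of discrete series of the identity component are interchanged by $\gamma$.)

Define $J_l(F')$, $W_l(F')$ and $\pi_l(F')$ for $G'$ in the same way. For a representation $\pi$ of $G'$, put $[\pi:V]=\dim\operatorname{Hom}_{Spin(n)}(V,\pi)$, where $Spin(n)$ is maximal compact in the identity component of $G'$. These multiplicities are classical. For example, $[J:V]=[V:W]$.

**Theorem 3.** *Let $\Pi$ and $\pi$ be irreducible representations of $G$ and $G'$.*

*(i) If $(\Pi,\pi)$ is not resonant, then $\operatorname{Ext}^i_{G'}(\Pi,\pi)=0$ for all $i>0$, and*
$$\dim\operatorname{Hom}_{G'}(\Pi,\pi)=\begin{cases}[\pi:V]&\text{if }\Pi=I_\delta(V,\lambda),\\[2pt] \sum_{i=0}^{j-1}(-1)^{j-1-i}[\pi:V_i(F)]&\text{if }\Pi=\Pi_j(F).\end{cases}$$

*(ii) If $(\Pi,\pi)$ is resonant, this dimension is $1$ when $(\Pi,\pi)\cong(\Pi_j(F),\pi_j(F'))$ for some $F'\subset F|_{G'}$ and $0\le j\le n$. Otherwise it is $0$.*

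Here Ext is the dual of Schwartz homology; see §6.

The proofs use several existing ideas. Multiplication by the defining function of the equator appears in Clerc's construction of Juhl's operators [Cl]. Products of Casimir operators are used by Čap and Souček [ČS]. Murakami used tilting modules for tensor products of $\mathfrak{sl}_2$ Verma modules [Mu]. The kernels in §5 are those of [KS2], and the Ext viewpoint is Prasad's [Pr].

## 2. Notation and standard facts

We say "Verma module" for "generalized Verma module". Let $E_a$ be the irreducible $Spin(d)$-module whose highest weight plus $\rho$ is $a$. For even $d$, let $a^*$ be $a$ with its last sign changed. For odd $d$, let $a^*=a$.

Write $V^\vee=E_a$, $W^\vee=E_b$, and
$$x=\tfrac n2-\lambda,\qquad y=\tfrac{n-1}2-\nu,\qquad M=M(x;a),\qquad\Delta=\Delta(y;b).$$
Then $(x;a)$ and $(y;b)$ are the highest weights plus $\rho$, and $k=x-y-\frac12$. An infinitesimal character is determined by the entries up to order and sign, together with their product in type $D$.

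Put $r=\lfloor n/2\rfloor$. The $i$-th **gap** of $a$ is the interval $(|a_{i+1}|,a_i)$, for $1\le i<r$. For odd $n$ there is also an $r$-th gap, $[0,a_r)$. We write $b\prec a$ if $[V:W]=1$. This holds exactly when $b_1-a_1\in\frac12+\mathbb Z$ and each $|b_i|$ lies in the $i$-th gap.

For real $x,y$, let $f_0\ge f_1\ge\cdots$ and $c_0\ge c_1\ge\cdots$ be the absolute values of the entries of $(x;a)$ and $(y;b)$. Resonance means that $x,y$ are real and
$$f_0>c_0>f_1>c_1>\cdots,\qquad f_i-c_l\in\tfrac12+\mathbb Z\ \text{ for all }i,l.\tag{2}$$

We use three standard facts about $\mathfrak{so}(d+2)$, for $d=n$ and $d=n-1$.

**(F1) Regular integral blocks** [Le, BC, ES]. The Verma module with first entry $f_i$ has degree $i$, and the one with first entry $-f_i$ has degree $d-i$. For distinct Verma modules $U,U'$ in the block, $\operatorname{Hom}(U,U')$ has dimension at most one. It is nonzero in exactly two cases:

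- $\deg U=\deg U'+1$ (a *BGG map*);
- $d$ is even, $\deg U+\deg U'=d$ and $\deg U>\deg U'$ (a *long map*).

Translation functors identify all these blocks, preserving Verma modules, degrees and duality.

**(F2) Tilting modules** [Hu, Chs. 9, 11]. Let $Y^\dagger$ denote the contravariant dual in parabolic category $\mathcal O$. If $Y$ has a Verma flag, then $\dim\operatorname{Hom}(Y,U^\dagger)$ is the flag multiplicity $(Y:U)$. A module $T$ is *tilting* if both $T$ and $T^\dagger$ have Verma flags. A tilting module is self-dual and is determined by its character. It satisfies $\dim\operatorname{Hom}(U,T)=(T:U)$, and its nilradical cohomology vanishes in positive degrees.

**(F3) Jantzen's sum formula** [Ja]. A Verma module with parameter $\Lambda$ has a filtration $M\supset M^1\supset M^2\supset\cdots$. Here $M^1$ is the radical, each layer has a nondegenerate contravariant form, and
$$\Sigma:=\sum_{i\ge1}\operatorname{ch}M^i=\sum_\beta\Theta(s_\beta\Lambda).$$
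The sum is over the roots $\beta$ of the nilradical with $\langle\Lambda,\beta^\vee\rangle\in\mathbb Z_{>0}$. The term $\Theta(x';a')$ is zero if $a'$ is singular for $\mathfrak{so}(d)$. Otherwise it is $\det(w)\operatorname{ch}M(x';wa')$, where $wa'$ is dominant.

We choose the Chevalley anti-involution of $\mathfrak g$ to restrict to that of $\mathfrak g'$. In an orthonormal basis, minus conjugation by $\operatorname{diag}(1,-1,1,-1,\dots)$ does this. Components for distinct $\mathfrak g'$-infinitesimal characters are then orthogonal under every contravariant form.

**Lemma 4.** *For the Verma module $M(x;a)$ of $\mathfrak{so}(d+2)$:*

*(a) It is simple if $d$ is even and $x-a_1\notin\mathbb Z$. It is also simple, for any $d$, if $x=-|a_i|$.*

*(b) If $x=|a_i|>0$, then $\Sigma=0$ for odd $d$, and $\Sigma=\operatorname{ch}M(-x;a^*)$ for even $d$.*

*(c) If $d$ is odd, $x>0$ and $x-a_1\in\frac12+\mathbb Z$, then $\Sigma=\operatorname{ch}M(-x;a^*)$.*

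*(d) If $d$ is odd and $x\in\{0,-\frac12\}$, then $\Sigma$ involves only modules $M(x';a')$ in which $a'$ has last entry $\frac12$.*

*(e) If $d$ is odd and $M_\bullet$ is a BGG resolution, the image of $M_{j+1}\to M_j$ has a nondegenerate contravariant form.*

*Proof.* The roots of the nilradical are $\epsilon_0\pm\epsilon_l$, together with $\epsilon_0$ for odd $d$. In the first case of (a), none is integral. In (c), only $\epsilon_0$ is integral.

If $|x|=|a_i|$, the roots $\epsilon_0\pm\epsilon_l$ with $l\ne i$ give singular terms. The other roots contribute only if $x>0$. In that case there is one term for even $d$, and there are two cancelling terms for odd $d$. This proves (a) and (b). In (d), each contributing reflection replaces an entry of $a$ by $-x$.

In (e), the reflections give each $M_i$ with $i>j$ once, with sign $(-1)^{i-j-1}$. By exactness of the resolution, $\Sigma$ is the character of the image. The image lies in $M_j^1$, so it equals $M_j^1$ and $M_j^2=0$. ∎

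When $\Sigma=\operatorname{ch}M(-x;a^*)$, a highest weight vector of the radical gives a nonzero map $M(-x;a^*)\to M(x;a)$.

## 3. The shift map and Juhl-type operators

Write $M(x;a)=\mathbb C[\xi_1,\dots,\xi_n]\otimes E_a$, where $\xi_1,\dots,\xi_{n-1}$ span the opposite nilradical of $\mathfrak g'$.

The linear function on the light cone that defines the equator is $G'$-invariant. Multiplication by it therefore intertwines principal series with parameters $\lambda+1$ and $\lambda$. In flat coordinates $z$ centred at $o$, it is multiplication by $z_n$. Transposing gives a surjective $\mathfrak g'$-homomorphism
$$\partial=\partial/\partial\xi_n:\ M(x;a)\longrightarrow M(x-1;a),\qquad \ker\partial=\bigoplus_{b\prec a}\Delta(x-\tfrac12;b).$$
Hence the submodules $M^{\le k}=\ker\partial^{k+1}$ satisfy
$$M^{\le k}/M^{\le k-1}\cong\bigoplus_{b\prec a}\Delta(x-\tfrac12-k;b).$$
We call these Verma modules the **factors** of $M$. A factor with larger first entry is **earlier**. Thus $\Delta$ is a factor exactly when $[V:W]=1$ and $k\in\mathbb N$.

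Fix $k\in\mathbb N$, $b\prec a$ and an inclusion $\iota:E_b\to E_a$. Let $y$ vary, with $x=y+k+\frac12$. A homomorphism $\Delta\to M$ is determined by its restriction to $E_b$, which is a homogeneous polynomial of degree $k$. Its coefficient of $\xi_n^k/k!$ is a scalar multiple of $\iota$. We call this scalar the **leading coefficient**.

Normalize the Casimir element $\Omega$ of $\mathfrak g'$, adding a constant, so that it acts on $\Delta(y;b)$ by $q(y;b)=y^2+\sum b_i^2$. Define
$$\varphi_k(y)=\prod_{m=1}^k\ \prod_{b'\prec a}\frac{\Omega-q(y+m;b')}{q(y;b)-q(y+m;b')}\ \Big(\frac{\xi_n^k}{k!}\otimes\iota\Big).\tag{3}$$
This is rational in $y$. The product of the numerators kills $M^{\le k-1}$, and $\mathfrak n'$ maps $\xi_n^k\otimes E_a$ into $M^{\le k-1}$. So $\varphi_k(y)$ defines a homomorphism $\Delta\to M$ with leading coefficient $1$.

For generic $y$, no other factor has the infinitesimal character of $\Delta$. Then $\varphi_k(y)$ spans $\operatorname{Hom}(\Delta,M)$. It follows that $\partial\varphi_k=\varphi_{k-1}$.

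Now fix $y$. Let $p(x)\ge0$ be the order of the pole of $\varphi_k$ at $y$, and put
$$\hat\varphi=\lim_{t\to0}t^{p(x)}\varphi_k(y+t).$$
This is a nonzero homomorphism $\Delta(y;b)\to M(x;a)$. The identity $\partial\varphi_k=\varphi_{k-1}$ has two consequences.

**(P1)** For $x'<x$ in $y+\frac12+\mathbb N$ we have $p(x')\le p(x)$. The inequality is strict exactly when $\partial^{x-x'}\hat\varphi=0$.

**(P2)** If $p(x)=0$, then $\hat\varphi$ is injective and its image meets $M^{\le k-1}$ trivially. If $p(x)>0$, its image lies in $M^{\le k-1}$, so $\Delta$ has a nonzero map to an earlier factor.

## 4. Proof of Theorem 1

### 4.1. The factors in one block

Fix $a$, the coset $x+\mathbb Z$, and an infinitesimal character $\chi'$ of $\mathfrak g'$. Let $S$ be the set of modules $\Delta(y;b)$ with infinitesimal character $\chi'$ such that $b\prec a$ and $y\in x+\frac12+\mathbb Z$. We may assume $S\ne\emptyset$. By (2), this holds automatically in the resonant case.

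Let $X(x)$ be the $\chi'$-component of $M(x;a)$. It has a Verma flag consisting of the members of $S$ with $y<x$, each occurring once. By the shift map, for $x'<x$ the module $X(x')$ is the quotient of $X(x)$ by the factors with $y>x'$. In particular:

> $X(x)\cong X(x')$ if no member of $S$ has $y$ between $x$ and $x'$.

If $x-a_1\notin\mathbb Z$ (the *non-integral case*), then $S\subset\{\Delta(y;b),\Delta(-y;b^*)\}$ for some $y,b$.

Otherwise, the absolute values of the entries of $\chi'$ consist of one number in each gap and one extra number. There are four possibilities. The last column follows from (2).

| Type | Position of the entries | Values of $y$ in $S$ | Resonant exactly when |
|---|---|---|---|
| I | extra entry $c>a_1$ | $c,\ -c$ | $\lvert x\rvert>c$ |
| II | $n$ even, extra entry $c<\lvert a_r\rvert$ | $c,\ -c$ | $\lvert x\rvert<c$ |
| III | $c$ occurs twice in gap $i$ | $c,\ -c$ | never |
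| IV | $u>v$ both lie in gap $i$ | $u,\ v,\ -v,\ -u$ | $v<\lvert x\rvert<u$ |

If $c=0$, then $S$ has one member. In type IV, call the four members $A,B,C,D$, in the order listed. Their degrees are
$$i-1,\qquad i,\qquad n-1-i,\qquad n-i.$$
The value $v=0$ occurs only for odd $n$ and $i=r$. In that case $B$ and $C$ differ by the sign of $b_r$.

### 4.2. Non-resonant components are tilting

Consider first the non-integral case, and apply Lemma 4(a). For even $n$, the module $M$ is simple, so $X(x)$ is self-dual. For odd $n$, all factors are simple, hence self-dual. In both cases $X(x)$ is tilting.

In the integral case, suppose $X(x)\ne0$. We find $x'$ such that $X(x')\cong X(x)$ and the Jantzen sum of $M(x';a)$ has no $\chi'$-component. The contravariant form is then nondegenerate on $X(x')$, which is therefore tilting. The table leaves the following cases.

- *Types II–IV, with $x$ larger than every $y$ in $S$.* Take $x'=a_1$ and use Lemma 4(b). The factors of $M(-a_1;a^*)$ have $y<-a_1$, whereas all entries of $\chi'$ have absolute value less than $a_1$.
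- *Type I, with $|x|<c$.* Take $x'=-a_1$ and use Lemma 4(a).
- *Type III with $|x|<c$, or type IV with $|x|<v$.* If $i<r$, take $x'=-|a_{i+1}|$ and use Lemma 4(a). If $i=r$, then $n$ is odd. Take the value $x'\in\{0,-\frac12\}$ in the coset of $x$ and use Lemma 4(d). All factors of the modules in that Jantzen sum have $b_r=0$, whereas $\chi'$ has no zero entry.

By (F2), this proves Theorem 1 in the non-resonant case.

### 4.3. Resonant components

Put $j=\deg M$ and $X=X(x)$. Write $\Delta_l$ for a Verma module of degree $l$ in the block $\chi'$. The table gives:

- If $j=n$, then $X=0$, and $e_1=0$.
- If $n/2\le j<n$, then $X=\Delta_j$. The theorem follows from (F1).
- If $j=0$, we are in type I, and $X$ has factors $\Delta_0,\Delta_{n-1}$.
- If $1\le j<n/2$, we are in type IV with $i=j$, and $X$ has factors $B=\Delta_j,\ C,\ D$.

In the last case $X=T/A$, where $T=X(a_1)$ is the tilting module with factors $A,B,C,D$. The embedding of $A$ is unique up to a scalar. This description is preserved by translation functors, so in determining the structure of $X$ we may assume $v>0$.

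In the last two cases, $Y=X/\Delta_j$ is then of the form $X(x')$ with $|x'|<c$ or $|x'|<v$. It is tilting by §4.2. Hence
$$\dim\operatorname{Hom}(\Delta,X)\le\dim\operatorname{Hom}(\Delta,\Delta_j)+(Y:\Delta).\tag{4}$$

**Even $n$.** We show that $X\cong\Delta_j\oplus Y$. The theorem then follows from (F1) and (F2), because there are no long maps.

For $j=0$, the splitting follows from (P2) and $\operatorname{Hom}(\Delta_{n-1},\Delta_0)=0$.

For $j\ge1$, dualize the surjection $T\to Y$ to obtain an injection $Y\to T$. By (F2), a simple submodule of $Y$ is an image of $C$ or of $D$. Every nonzero map $C\to Y$ is injective, and $C$ is not simple. So every simple submodule of $Y$ is an image of $D$. By (F1), $D$ has no nonzero map to $A$ or $B$. Therefore the composite $Y\to T\to Y$ is injective, hence bijective. Thus $T\to Y$ splits, and so does $X\to Y$.

**Odd $n$, $j=r$.** Both $B$ and $C$ have degree $r$, so $B\oplus C\subset X$ by (F1) and (P2). The two BGG maps from $D$ give $\dim\operatorname{Hom}(D,X)\ge2$. By (4), the dimensions are exactly $1,1,2$ for $\Delta=B,C,D$, and $0$ otherwise, as asserted.

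**Odd $n$, $j<r$.** Each factor has the nonzero map $\hat\varphi$ to $X$. Each $\Delta_{j+1}$ is not a factor, and maps to $X$ through $\Delta_j$. These lower bounds agree with (4), except for $\Delta=\Delta_{n-1-j}$, where the long map makes the upper bound $2$. We must show that the dimension is $1$ there.

Let $M_\bullet$ be the BGG resolution containing $M=M_j$, with $M_{-1}$ the finite-dimensional module. Let $Q$ be the image of $M_{j+1}$, so that $0\to Q\to M_j\to M_{j-1}$ is exact.

We have $\operatorname{Hom}(\Delta,M_{j-1})=0$. For $j=0$ this is because $\Delta$ has no finite-dimensional quotient. For $j\ge1$ it follows from (4) applied to $M_{j-1}$, since $n-1-j\notin\{j-1,\,j,\,n-j,\,n-j+1\}$.

By Lemma 4(e), the component $Q_{\chi'}$ is self-dual. Consequently
$$\operatorname{Hom}(\Delta,M_j)=\operatorname{Hom}(\Delta,Q_{\chi'})\cong\operatorname{Hom}(Q_{\chi'},\Delta^\dagger)\subset\operatorname{Hom}\big((M_{j+1})_{\chi'},\Delta^\dagger\big).$$
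The last space has dimension at most one by (F2). This proves Theorem 1. ∎

The proof also shows, for odd $n$:
$$\begin{aligned}&\text{if } j<r,\text{ every map }\Delta_{n-1-j}\to X\text{ lands in }\Delta_j;\\ &\text{if } j=r,\text{ every map }D\to X\text{ lands in }B\oplus C.\end{aligned}\tag{5}$$

## 5. Proof of Theorem 2

### 5.1. Reduction to a residue

By Frobenius reciprocity, $\operatorname{Hom}_{G'}(I,J)$ is a space of $P'$-equivariant distribution sections on $S^n$. Those supported at $o$ are the differential operators.

Identify $S^n\setminus\{o\}=NwP/P$ with $\mathbb R^n$, choosing the Weyl element $w$ in the identity component and centralizing $Spin(n-1)$. In these coordinates $t$, the group $P'$ acts by translations and rotations in $t_1,\dots,t_{n-1}$, by dilations, and by $t\mapsto-t$. An equivariant distribution therefore depends only on $t_n$. It is homogeneous of degree $s=\lambda+\nu-n=-x-y-\frac12$, and has a parity $\kappa\in\{0,1\}$ determined by $\delta,\varepsilon$.

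So the equivariant distributions on $S^n\setminus\{o\}$ form a space of dimension $[V:W]$. When this is nonzero, it is spanned by $h(t_n)\operatorname{pr}_W$, where
$$h(t)=\frac{|t|^s(\operatorname{sign}t)^\kappa}{\Gamma\big(\frac{s+\kappa+1}2\big)}.$$
The distribution $h$ is entire in $s$ and is never zero. After inversion, this generator becomes, up to a nonzero constant,
$$K(z)=h(z_n)\,|z|^{-2\nu}\operatorname{pr}_W\circ V(\mathbf e_n\omega),\qquad\omega=z/|z|,\quad z\neq0.$$
Here $\mathbf e_n\omega\in Spin(n)$ is a Clifford product. The distribution $K$ has degree $-n-k$ and parity $\delta/\varepsilon$.

We must decide when $K$ extends equivariantly across $0$. We use the theory of homogeneous distributions [Hö, §3.2].

The distribution $|z|^{-2\tau}K$ is equivariant for the parameters $(\lambda-\tau,\nu+\tau)$. For generic $\tau$ it has a unique homogeneous extension. This extension is equivariant, because any defect would be supported at $0$ and homogeneous of non-integral degree. The extension is meromorphic in $\tau$, with simple poles.

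The residue at $\tau=0$ vanishes unless $k\in\mathbb N$ and $\eta=1$. In that case it is a nonzero constant times the equivariant functional
$$R(f)=\sum_{|\alpha|=k}\big\langle K|_{|z|=1},\,\omega^\alpha\big\rangle\,\frac{\partial^\alpha f(0)}{\alpha!}.$$
If the residue vanishes, the value at $\tau=0$ is an equivariant extension of $K$. If $R\neq0$, then $K$ has no homogeneous extension.

By §4.3, $e_0=1$ implies that $\Delta$ is a factor of $M$. So Theorem 2 follows from Theorem 1 and the next proposition.

**Proposition 5.** *Suppose $b\prec a$, $k\in\mathbb N$ and $\eta=1$. Then $R=0$ if and only if $e_0=1$.*

### 5.2. The leading coefficient of the residue

Let $y$ vary with $k$ fixed. Then $R(y)$ is an entire family of homomorphisms $\Delta\to M$. By generic uniqueness, $R(y)=\ell(y)\varphi_k(y)$, where $\ell$ is its leading coefficient. Thus
$$p(x)\le\operatorname{ord}_y\ell,\quad\text{with equality exactly when }R(y)\ne0.\tag{6}$$
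Taking $\alpha=(0,\dots,0,k)$ gives, up to a nonzero constant,
$$\ell(y)=\frac{\mathbf c(-y)}{\Gamma\big(\frac{s+\kappa+1}2\big)},\qquad \mathbf c(\zeta)\operatorname{pr}_W=\int_{\omega_n>0}\omega_n^{2\zeta-1}\operatorname{pr}_W\circ V(\mathbf e_n\omega)\,d\omega .$$
Substitute $\omega=(t,1)/\sqrt{1+|t|^2}$ with $t\in\mathbb R^{n-1}$. This identifies $\mathbf c$ with Harish-Chandra's $C$-function of $Spin(n,1)$ on the $W$-component of the $K$-type $V$. By [EKM, Thm. 8.2], up to a nonzero constant,
$$\mathbf c(\zeta)=\frac{\prod_i\Gamma(\zeta+b_i)\Gamma(\zeta-b_i)}{\prod_i\Gamma(\zeta+\frac12+a_i)\Gamma(\zeta+\frac12-a_i)}\times\begin{cases}1&n\text{ odd},\\ 2^{-2\zeta}\,\Gamma(2\zeta)&n\text{ even}.\end{cases}$$

Put $\theta=\mathbf 1\big(y-b_1\in\frac{n-1}2+\mathbb Z\big)$. Put $o_0=1$ if $\Delta$ is one of the following, and $o_0=0$ otherwise:

- the factor with $y=c$ in type I;
- the factor with $y=-c<0$ in type II;
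- a factor with $y=v$ or $y=-u$ in type IV.

In the integral case, the order of $\mathbf c(-y)$ is
$$\#\{\pm a_i<y\}-\#\{\pm b_i\le y\}-\mathbf 1(n\text{ even},\ y\ge0),$$
where both signs are counted, with multiplicity. In the non-integral case the order is $-\mathbf 1(n\text{ even},\ 2y\in\mathbb N)$. Since $b\prec a$, in both cases this equals $o_0-\mathbf 1(\theta=1,\ y\ge0)$.

Since $\eta=1$, we have $\kappa\equiv k$ modulo $2$ for tensorial $V$, and $\kappa\equiv k+1$ for spinorial $V$. Hence the reciprocal Gamma factor in $\ell$ has order $\mathbf 1(\theta=1,\ x+y>0)$. Using $x>y$, we obtain
$$\operatorname{ord}_y\ell=o_0+\mathbf 1(\theta=1,\ -x<y<0).\tag{7}$$

### 5.3. Proof of Proposition 5

Suppose $e_0=1$. By §4.3, $\Delta$ has no nonzero map to an earlier factor, so $p(x)=0$. Formula (7) gives $\operatorname{ord}_y\ell=1$. Hence $R=0$.

Suppose $e_0=0$. By (6), it suffices to prove $p(x)\ge\operatorname{ord}_y\ell$. We use the following observation.

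> $(*)$ Suppose $X(x)$ is tilting, and $\Delta$ has a nonzero map to its earliest factor $\Delta(y_1;b')$, where $y_1>y$. Then $p(x)>p(y_1-\frac12)\geq0$.

Indeed, $\operatorname{Hom}(\Delta,X(x))$ is one-dimensional. So $\hat\varphi$ lands in the earliest factor, and (P1) applies.

By (7), the cases with $e_0=0$ and $\operatorname{ord}_y\ell>0$ are the following.

1. *$-x<y<0$, in one of three settings: the non-integral case with $n$ even and $2y\in\mathbb Z$; type II; type III with $n$ odd.* The order is $1$. Apply $(*)$, using the map given by Lemma 4(c), (F1) and Lemma 4(b), respectively.
2. *Type I, $n$ odd, $y=-c$, $x>c$.* The order is $1$, and $p(x)\ge1$ by (5).
3. *Type IV, $x>u$, with $\Delta=B$, or with $\Delta=C$, $n$ odd and $i=r$.* The order is $1$. Apply $(*)$ to the BGG map into $A$.
4. *Type IV, $n$ odd, $i<r$, $\Delta=C$, $x>v$.* The order is $1$. For $x<u$ we have $p(x)\ge1$ by (5). By (P1), this persists for larger $x$.
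5. *Type IV, $\Delta=D$, $x>-v$.* The order is $1+\mathbf 1(n\text{ odd},\ x>u)$. If $v>0$, apply $(*)$ to $D\to C$ in the range $|x|<v$. If $v=0$, apply (5) in the range $0<x<u$. With (P1), this gives $p(x)\ge1$ for all $x>-v$. If $n$ is odd and $x>u$, apply $(*)$ to the long map $D\to A$. This gives $p(x)>p(u-\frac12)\ge1$.

This proves Proposition 5 and Theorem 2. ∎

The proof also determines the exponent in the definition of $\hat\varphi$: it is the right side of (7) minus $e_0$.

## 6. Proof of Theorem 3

### 6.1. Vanishing of Ext

Let $H_i(\Pi,\pi)$ be the Schwartz homology $H_i(G',\Pi\,\hat\otimes\,\pi^\vee)$, and let $\operatorname{Ext}^i_{G'}(\Pi,\pi)$ be its dual. We use the following properties from [CS]. Schwartz homology equals relative Lie algebra homology with respect to a maximal compact subgroup. It has long exact sequences and satisfies Shapiro's lemma. It is Hausdorff when finite-dimensional, and in that case $\operatorname{Ext}^0=\operatorname{Hom}$.

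Fix a non-resonant pair of infinitesimal characters, and let $I,J$ be principal series with these characters. By Shapiro's lemma, $H_i(I,J)=H_i(P',I\otimes W^\vee)$, where $W$ denotes the inducing $P'$-module. Taking Taylor series at $o$ gives an exact sequence
$$0\to\mathcal S(\mathbb R^n)\otimes V\to I\to M^*\to0,$$
where $M^*$ is the full linear dual of $M$.

The $\mathfrak n'$-homology of $\mathcal S(\mathbb R^n)$ is $\mathcal S(\mathbb R)$, in degree zero. On this space $H$ acts, up to sign, by $t\frac d{dt}$ plus a constant. That operator is injective, with a one-dimensional cokernel in each parity. So the first term has homology only in degree zero, of dimension $[V:W]$.

The homology of the last term in degree $i$ is dual to the Levi invariants in
$$\big(H^i(\mathfrak n',M)\oplus H^{i-1}(\mathfrak n',M)\big)\otimes W.$$
By the Casselman–Osborne lemma, only the component of $M$ with the infinitesimal character of $\Delta$ contributes. This component is tilting. So the homology vanishes for $i\ge2$, and has equal finite dimensions for $i=0,1$.

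It follows that $H_i(I,J)=0$ for $i\ge2$, and that
$$\dim H_0(I,J)-\dim H_1(I,J)=[V:W].$$
Theorem 2 gives $\dim H_0(I,J)=[V:W]$. Hence $H_1(I,J)=0$ as well.

We now prove by descending induction on $i\ge1$ that $\operatorname{Ext}^i$ vanishes on all pairs with these generalized infinitesimal characters. This is clear for $i>n$. For the inductive step we may assume $\Pi$ and $\pi$ are irreducible. Choose $\Pi\hookrightarrow I$ and $J\twoheadrightarrow\pi$. The vanishing of $\operatorname{Ext}^{i+1}$ gives surjections
$$0=\operatorname{Ext}^i(I,J)\twoheadrightarrow\operatorname{Ext}^i(\Pi,J)\twoheadrightarrow\operatorname{Ext}^i(\Pi,\pi).$$
All the groups $H_0$ are finite-dimensional, by right exactness and the principal series case. So $\dim\operatorname{Hom}_{G'}$ is additive in both variables.

### 6.2. Non-resonant multiplicities

We claim that $\dim\operatorname{Hom}_{G'}(I,\pi)=[\pi:V]$ whenever $(I,\pi)$ is non-resonant, even if $I$ is reducible. For $\pi=J$ this is Theorem 2. By additivity and the BGG complex, it remains to treat finite-dimensional $\pi$. By §6.1, it suffices to compute the Euler characteristic.

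The complement of the equator is the single orbit $G'/Spin(n)$. By Shapiro's lemma, the Schwartz sections on it contribute $[\pi:V]$.

The quotient of $I$ by these sections is the space of formal expansions along the equator. Its graded pieces are sums of principal series of $G'$, and each infinitesimal character occurs in only finitely many of them. It is therefore a product of finite-length representations with distinct generalized infinitesimal characters. The homology complex commutes with this product, and by Wigner's lemma only one term contributes.

For a principal series $J'$, Shapiro's lemma identifies $H_*(J',\pi)$ with the $P'$-homology of a finite-dimensional module. Its Euler characteristic is zero, because the complex has the tensor factor $\Lambda^*(\mathbb CH)$. This proves the claim.

Finally, $\operatorname{Hom}_{G'}(F,\pi)=0$ by non-resonance. Additivity on the sequences $0\to\Pi_i(F)\to I_i(F)\to\Pi_{i+1}(F)\to0$ completes the proof of (i).

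### 6.3. Resonant multiplicities

Fix $F'\subset F|_{G'}$ and drop both from the notation. For $\sigma\in\{1,\mathrm{sgn}\}$ put
$$m(j,l,\sigma)=\dim\operatorname{Hom}_{G'}(\Pi_j,\pi_l\otimes\sigma).$$
By (1),
$$m(j,l,\sigma)=m(n+1-j,\,l,\,\sigma\,\mathrm{sgn}^n)=m(j,\,n-l,\,\sigma\,\mathrm{sgn}^{n-1}).\tag{8}$$
So we may take $0\le j\le\frac{n+1}2$ and $0\le l\le\frac n2$. In this range, (ii) says that $m=1$ for $(l,\sigma)=(j,1)$ and $(l,\sigma)=(j-1,\mathrm{sgn})$, and that $m=0$ otherwise. Here $\sigma$ is immaterial if $j=\frac{n+1}2$ or $l=\frac n2$. The case $j=0$ is finite-dimensional branching, so assume $j\ge1$.

In the middle degree, let $I_i$ and $J_l$ now denote either summand. Then $I_{j-1}$ surjects onto $\Pi_j$, and $\pi_l$ embeds in $J_l$. Put $\bar\imath=\min(i,n-i)$ and $\bar l=\min(l,n-1-l)$. By (2), $[V_i:W_l]=\mathbf 1(\bar\imath-\bar l\in\{0,1\})$. So Theorem 2 reads
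$$\dim\operatorname{Hom}_{G'}(I_i,J_l\otimes\sigma)=\mathbf 1\big(\bar\imath-\bar l\in\{0,1\}\big)+\mathbf 1\big(\sigma=1,\ l-i\in\{0,1\}\big).\tag{9}$$

**Upper bounds.** If $l\ge j$, apply (9) to $I_{j-1}$ and $J_l\otimes\sigma$, choosing $\sigma=\mathrm{sgn}$ when $l=\frac n2$. This gives exactly the required upper bound.

If $1\le l<j$, use (8) and apply (9) to $I_{n-j}$ and $J_{n-l}\otimes\sigma\,\mathrm{sgn}$, choosing $\sigma=1$ when $j=\frac{n+1}2$. This again gives the required bound.

Now let $l=0$. Up to a sign twist, $\Pi_j$ is a quotient of $I_{n-j}$. The parameter of $V_{n-j}$ has first entry $f_0>c_0$, so $[F':V_{n-j}]=0$. Therefore any map $I_{n-j}\to F'\otimes\sigma\subset J_0\otimes\sigma$ has its distribution kernel supported on the equator.

There are no differential operators here, since $k<0$. So a nonzero map forces the distribution $h$ of §5.1 to be supported at $0$. For a given $s$, this happens for at most one parity. Hence
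$$m(j,0,1)+m(j,0,\mathrm{sgn})\le[V_{n-j}:W_0].\tag{10}$$
The right side vanishes unless $j=1$ or $(n,j)=(3,2)$. In the latter case the two terms on the left are equal, so both vanish. For $j=1$, (10) will give $m(1,0,1)=0$ once we know that $m(1,0,\mathrm{sgn})\ne0$.

**Existence.** By (8), it remains to prove $m(j,j,1)\ne0$ for $1\le j\le n$.

The pair $(I_{j-1},J_{j-1})$ has $e_0=\eta=1$. By §5.3 there is a differential operator $I_{j-1}\to J_{j-1}$ with nonzero leading coefficient. Applying it to sections $z_n^kf$ shows that its image contains every section compactly supported in the flat chart. By equivariance and a partition of unity, it is surjective. Composing with $J_{j-1}\twoheadrightarrow\pi_j$ gives
$$m(j-1,j,1)+m(j,j,1)\ge1.$$
By (8) and the vanishing already proved, the first term is zero unless $j=r+1$.

If $j=r+1$ and $n$ is even, the two terms are equal by (1), so both are nonzero.

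If $j=r+1$ and $n$ is odd, then $J_r\cong\pi_r\cong\pi_{r+1}$. By (9), $\operatorname{Hom}_{G'}(I_r,J_r)$ has dimension $2$. Since $m(r,r,1)\le1$, we get $m(r+1,r+1,1)\ge1$.

This proves Theorem 3. ∎

## References

- [BC] B. Boe, D. Collingwood, *A comparison theory for the structure of induced representations*, J. Algebra 94 (1985); II, Math. Z. 190 (1985).
- [ČS] A. Čap, V. Souček, *Curved Casimir operators and the BGG machinery*, SIGMA 3 (2007).
- [CS] Y. Chen, B. Sun, *Schwartz homologies of representations of almost linear Nash groups*, J. Funct. Anal. 280 (2021).
- [Cl] J.-L. Clerc, *Another approach to Juhl's conformally covariant differential operators from $S^n$ to $S^{n-1}$*, SIGMA 13 (2017).
- [Co] D. Collingwood, *Representations of rank one Lie groups*, Pitman, 1985.
- [EKM] M. Eguchi, S. Koizumi, M. Mamiuda, *The expressions of the Harish-Chandra C-functions of semisimple Lie groups Spin(n,1), SU(n,1)*, J. Math. Soc. Japan 51 (1999).
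- [ES] M. Eastwood, J. Slovák, *Semiholonomic Verma modules*, J. Algebra 197 (1997).
- [FJS] M. Fischmann, A. Juhl, P. Somberg, *Conformal symmetry breaking differential operators on differential forms*, arXiv:1605.04517.
- [Hö] L. Hörmander, *The analysis of linear partial differential operators I*, Springer.
- [Hu] J. Humphreys, *Representations of semisimple Lie algebras in the BGG category $\mathcal O$*, AMS, 2008.
- [Ja] J. C. Jantzen, *Kontravariante Formen auf induzierten Darstellungen halbeinfacher Lie-Algebren*, Math. Ann. 226 (1977).
- [Ju] A. Juhl, *Families of conformally covariant differential operators, Q-curvature and holography*, Birkhäuser, 2009.
- [K] T. Kobayashi, *Stability of branching multiplicities for orthogonal Gelfand pairs*, arXiv:2604.22262.
- [KKP] T. Kobayashi, T. Kubo, M. Pevzner, *Conformal symmetry breaking operators for differential forms on spheres*, Lecture Notes in Math. 2170, 2016.
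- [KOSS] T. Kobayashi, B. Ørsted, P. Somberg, V. Souček, *Branching laws for Verma modules and applications in parabolic geometry. I*, arXiv:1305.6040.
- [KS1] T. Kobayashi, B. Speh, *Symmetry breaking for representations of rank one orthogonal groups*, Mem. AMS 238 (2015).
- [KS2] T. Kobayashi, B. Speh, *Symmetry breaking for representations of rank one orthogonal groups II*, Lecture Notes in Math. 2234, 2018.
- [KS3] T. Kobayashi, B. Speh, *Distinguished representations of $SO(n+1,1)\times SO(n,1)$, periods and branching laws*, arXiv:1907.05890.
- [Le] J. Lepowsky, *A generalization of the Bernstein–Gelfand–Gelfand resolution*, J. Algebra 49 (1977).
- [Mu] R. Murakami, *Branching problem of tensoring two Verma modules and its application to differential symmetry breaking operators*, arXiv:2403.19106.
- [Pr] D. Prasad, *Ext-analogues of branching laws*, Proc. ICM 2018.
- [PV] V. Pérez-Valdés, *On sporadic symmetry breaking operators for principal series representations of the de Sitter and Lorentz groups*, arXiv:2506.23064; see also arXiv:2504.01977.
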